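\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\B}{\mathcal{B}}
\newcommand{\Fam}{\mathcal{S}}
\newcommand{\np}{\mathrm{NP}}
\newcommand{\conp}{\mathrm{coNP}}
\newcommand{\Size}{\textup{\textsc{Size}}}
\newcommand{\Test}{\textup{\textsc{Test}}}
\newcommand{\Odd}{\textup{\textsc{Odd}}}
\newcommand{\Gap}{\textup{\textsc{Gap}}}
\newcommand{\Find}{\textup{\textsc{Find}}}

\title{The Complexity of Recognizing and Approximating\\ Minimal Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Boolean formula is minimal if no smaller formula computes the same function.
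The problem of recognizing minimal formulas led Meyer and Stockmeyer to define
the polynomial hierarchy in 1972. It lies in $\Pi_2^p$, and Hemaspaandra and
Wechsung proved it $\conp$-hard. We show that it is $\Pi_2^p$-complete. We also
show that, for some $\varepsilon>0$, it is $\Sigma_2^p$-hard to approximate
within a factor of $N^{\varepsilon}$ the optimal size of a given formula of
size~$N$. Both results hold for monotone formulas as well, and both strengthen
the recent theorem of Jaakkola that formula minimization is
$\Sigma_2^p$-complete under many-one reductions. For every finite set of
connectives with constants, we show that minimization is either in polynomial
time or $\Sigma_2^p$-complete. Unless the polynomial hierarchy collapses, even
a polynomial-time algorithm with a satisfiability oracle must therefore miss
the optimal size of some formulas by a polynomial factor.
\end{abstract}

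\section{Introduction}
\label{sec:intro}

Replacing a logical expression by a smaller one with the same meaning is a
basic task in logic design and knowledge representation. It also has a special
place in complexity theory. Meyer and Stockmeyer~\cite{MS72} considered the set
of Boolean formulas that have no shorter equivalent, which they called
\textsc{Minimal}. A formula belongs to this set if \emph{for every} shorter
formula \emph{there is} an assignment on which the two differ. This alternation
of quantifiers motivated their definition of the polynomial hierarchy, and it
places \textsc{Minimal} in~$\Pi_2^p$.

Most later work concerns a variant stated by Garey and Johnson~\cite{GJ79}:
given a formula and a number~$k$, is there an equivalent formula of size at
most~$k$? Hemaspaandra and Wechsung~\cite{HW02} proved this variant
$\Theta_2^p$-hard. Umans showed that its analogue for disjunctive normal forms
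is $\Sigma_2^p$-complete~\cite{Uma01} and $\Sigma_2^p$-hard to
approximate~\cite{Uma99}. For unrestricted formulas, Buchfuhrer and
Umans~\cite{BU11} obtained $\Sigma_2^p$-completeness under Turing reductions,
and Jaakkola~\cite{Jaa26} has recently obtained it under many-one reductions.
Hemaspaandra and Schnoor~\cite{HS11} considered arbitrary finite sets of
connectives and proved that the problem is always either in polynomial time or
$\conp$-hard.

This paper answers two questions that were left open in~\cite{BU11}. The first
is the complexity of \textsc{Minimal} itself, for which the best lower bound we
are aware of is $\conp$-hardness~\cite{HW97}. We prove that \textsc{Minimal} is
$\Pi_2^p$-complete. The second is whether minimization of unrestricted formulas
remains $\Sigma_2^p$-hard when an approximate answer suffices. We prove that it
does, even for a polynomial approximation factor. Our reductions produce
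monotone formulas, whereas our lower bounds allow negation, so both theorems
cover monotone formulas too. In addition, for sets of connectives with
constants, we raise the hard side of the dichotomy in~\cite{HS11} to
$\Sigma_2^p$-completeness.

Our reduction to \textsc{Minimal} resembles the work of Baumeister, Brandt,
Fischer, Hoffmann, and Rothe~\cite{BBF+13} on covering sets in social choice.
They construct instances that come with an explicit solution. Each part of this
solution is held in place by the construction, and the solution is minimal
exactly when a given formula is unsatisfiable. This makes minimal solutions hard
to recognize and hard to find, although one always exists. They then combine
several instances by Wagner's technique~\cite{Wag87}. We follow them in this last step, one
level higher in the hierarchy, for our result on the parity of the optimal
size. The gadgets are necessarily different, and the approximation
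result needs a further lower bound argument. Other ideas that we borrow are
credited in Section~\ref{sec:results}.

\section{Definitions and Notation}
\label{sec:defs}

\begin{definition}[Formulas]
A \emph{basis} is a finite set $\B$ of Boolean functions. A
\emph{$\B$-formula} is a rooted tree whose inner nodes (\emph{gates}) are
labeled with functions from $\B$ and whose leaves are labeled with variables or
with the constants $0$ and~$1$. Its \emph{size} $|\varphi|$ is the number of
leaves labeled with variables. We write $L_\B(f)$ for the least size of a
$\B$-formula computing~$f$, and call $\varphi$ \emph{minimal} if
$|\varphi|=L_\B(\varphi)$.
\end{definition}

When no basis is named, it is $\{\wedge,\vee,\neg\}$ with binary $\wedge$
and~$\vee$. Such a formula can be put into \emph{negation normal form}, where
only variables are negated, without changing its size. A formula over
$\{\wedge,\vee\}$ is \emph{monotone}. By a \emph{read-once} formula we mean a
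monotone formula without constants in which no variable occurs twice. A
read-once formula is false when all its variables are false and true when all
are true. For each of its variables~$v$, some assignment to the other variables
reduces it to~$v$.

\begin{definition}[Weights]
Let $w$ assign a positive integer to each variable of~$f$. The \emph{weight}
$|\varphi|_w$ of a formula in these variables is the sum of $w(v)$ over all
occurrences of variables~$v$. The least weight of a $\B$-formula for $f$ is
$L_{\B,w}(f)$. The \emph{expansion} $f^w$ results from replacing each variable
$v$ by a conjunction of $w(v)$ new variables. Expansions of formulas are defined
in the same way.
\end{definition}

\begin{definition}[Easy and Hard Bases]
A basis is \emph{easy} if all its nonconstant functions are disjunctions of some
of their arguments, or all are conjunctions of some of their arguments, or all
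are affine over $\mathbb{F}_2$. Every other basis is \emph{hard}.
\end{definition}

For a fixed basis $\B$, we study five problems. In each of them the input
contains a $\B$-formula~$\varphi$, and $N=|\varphi|$.
\begin{enumerate}
\item $\Size$: Given $\varphi$ and an integer $k$, is $L_\B(\varphi)\le k$?
\item $\Test$: Is $\varphi$ minimal? This is the problem \textsc{Minimal}.
\item $\Odd$: Is $L_\B(\varphi)$ odd?
\item $\Gap_\gamma$: Given $\varphi$ and $k$, distinguish the case
  $L_\B(\varphi)\le k$ from the case $L_\B(\varphi)>\gamma k$. The factor
  $\gamma\ge1$ may depend on~$N$.
\item $\Find$: Output a minimal $\B$-formula equivalent to $\varphi$.
\end{enumerate}

All hardness results refer to deterministic polynomial-time many-one
reductions. A \emph{sentence} is a quantified formula
$\Phi=\exists x\,\forall x'\,\mu(x,x')$ with at least one existential variable.
An assignment $\alpha$ to $x$ is \emph{good} if $\mu(\alpha,x')$ holds for
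all~$x'$, and \emph{bad} otherwise. Being bad is an $\np$ property. Deciding
whether a sentence is true is $\Sigma_2^p$-complete~\cite{Sto76,Wra76}. The class
$\Theta_3^p$ consists of the languages decidable in polynomial time with one
round of parallel queries to a $\Sigma_2^p$ oracle. Finally,
$\Delta_2^p=\mathrm{P}^{\np}$, and $\mathrm{FP}^{\np}$ is the corresponding class
of functions.

\section{Results and Discussion}
\label{sec:results}

\subparagraph{Results.}
For easy bases, a minimal equivalent formula can be computed in polynomial
time~\cite{HS11}. For hard bases, we
\begin{enumerate}
\item determine the complexity of $\Test$ and $\Odd$ for the standard and the
  monotone basis,
\item prove $\Sigma_2^p$-hardness of approximation within a polynomial factor
  for these two bases, and
\item prove $\Sigma_2^p$-hardness of approximation within every factor below $2$
  for all hard bases.
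\end{enumerate}

\begin{theorem}
\label{thm:main}
There is an $\varepsilon>0$ for which all entries of Table~\ref{tab:main} hold.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Problem & $\{\wedge,\vee,\neg\}$ & $\{\wedge,\vee\}$ & every hard basis\\
\midrule
$\Size$ & $\Sigma_2^p$-complete \cite{BU11,Jaa26} & $\Sigma_2^p$-complete
  & $\Sigma_2^p$-complete\\[0.4ex]
$\Test$ & $\Pi_2^p$-complete & $\Pi_2^p$-complete & in $\Pi_2^p$\\[0.4ex]
$\Odd$ & $\Theta_3^p$-complete & $\Theta_3^p$-complete & in $\Theta_3^p$\\[0.4ex]
$\Gap_\gamma$ & $\Sigma_2^p$-hard, $\gamma=N^\varepsilon$
  & $\Sigma_2^p$-hard, $\gamma=N^\varepsilon$
  & $\Sigma_2^p$-hard, any fixed $\gamma<2$\\[0.4ex]
$\Find$ & \multicolumn{3}{c}{not in $\mathrm{FP}^{\np}$ unless
  $\Sigma_2^p=\Delta_2^p$}\\
\bottomrule
\end{tabular}
\caption{Complexity of formula minimization. The cited entry is earlier work,
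and the entry for $\Find$ follows from it in the first column. The upper bounds
are routine.}
\label{tab:main}
\end{table}

Section~\ref{sec:constructions} builds and analyzes the formulas that we need,
and Section~\ref{sec:proofs} derives the theorem from them.

\subparagraph{Discussion.}
Hardness of $\Size$ does not by itself give hardness of $\Test$. A reduction to
$\Size$ may output a wasteful formula, provided that it chooses the bound $k$
correctly. A reduction to $\Test$ must, on a false sentence, output a formula
from which not a single occurrence can be saved. This includes the part of the
formula that encodes the sentence. We arrange that every variable occurs at
most twice in that part, and that each occurrence is needed for a reason that
does not depend on the sentence. Conversely, $\Test$ reduces to the complement
of $\Size$ by taking $k=N-1$.

For approximation, the class $\Sigma_2^p$ is essential. Large factors are
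trivially $\conp$-hard to achieve, because unsatisfiable formulas have optimal
size zero. A satisfiability oracle removes that obstacle, but it does not remove
ours. Our proof separates a formula into small pieces and shows that some
variable cannot influence the output when it should.

Several ingredients come from earlier work. Buchfuhrer and Umans~\cite{BU11}
introduced the weights that we use. They also used a heavy variable to isolate a
subformula that must solve a succinct covering problem. Gaps for such covering
problems are due to Umans~\cite{Uma99}, and Construction~\ref{con:code} is an
elementary version of his method. Encoding satisfiability with two occurrences
per variable is a standard device (see~\cite{HS90}). Decompositions like the one
in Lemma~\ref{lem:pieces} appear, for example, in~\cite{IMZ12}, and the counting
in Claim~\ref{cl:anybasis} is in the style of Ne\v{c}iporuk~\cite{Nec66}.

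We have not tried to optimize~$\varepsilon$. For bases such as
$\{\wedge,\oplus\}$, our methods settle neither the complexity of $\Test$ nor
that of approximation within factors of $2$ or more. The last column of the
table also relies on constants being available.

\section{Constructions}
\label{sec:constructions}

All our reductions start from a family of sets. They produce one formula for
each hitting set of the family, and all these formulas compute the same
function. One hitting set is always known, which gives the reduction a formula
to output. The main work is to prove that a small formula for the function
exists only if there is a small hitting set.

\subsection{Hitting Sets and Selectors}

The following two lemmas allow us to work with weights and with monotone
formulas.

\begin{lemma}
\label{lem:basis}
If $\B$ is hard, then $x\wedge y$ and $x\vee y$ have $\B$-formulas of size two.
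\end{lemma}

\begin{proof}
Suppose first that all functions in $\B$ are monotone. One of them is neither
constant nor a disjunction, so it has a minimal true point with at least two
ones. Keep two of these positions as variables and fix all other arguments as in
that point. The result is $x\wedge y$. The dual argument gives $x\vee y$.

Otherwise, fixing all but one argument of a nonmonotone function gives $\neg x$.
Some function in $\B$ is not affine, so for two of its arguments $x,y$ it has the
form $xyf_1\oplus xf_2\oplus yf_3\oplus f_4$, where the $f_i$ depend only on the
other arguments and $f_1\not\equiv0$. Fixing those arguments so that $f_1=1$
gives $x\wedge y$ up to negations of the inputs and the output. With $\neg$ we
obtain both connectives.
\end{proof}

Thus a monotone formula can be translated in polynomial time into any hard
basis, without changing its size or weight.

\begin{lemma}[Buchfuhrer and Umans~\cite{BU11}, for the standard basis]
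\label{lem:weights}
If $\B$ is hard, then $L_\B(f^w)=L_{\B,w}(f)$.
\end{lemma}

\begin{proof}
Expanding a formula for $f$ shows ``$\le$''. Conversely, take a formula for
$f^w$. For each~$v$, keep a copy of $v$ with the fewest occurrences, rename it
$v$, and set the other copies to~$1$. The result computes~$f$, and its weight is
at most the size of the original formula.
\end{proof}

Let $A$ be a finite set, and let $\theta$ be a formula whose variables include
$\sigma_a$ for $a\in A$. We say that $\theta$ \emph{presents} the family $\Fam$
of all sets $\{a\in A\mid\sigma_a=1\}$ that arise from satisfying assignments
of~$\theta$. By the Cook--Levin theorem, a presenting formula can be constructed
in polynomial time whenever membership in $\Fam$ is an $\np$ condition. A
\emph{hitting set} is a set $I\subseteq A$ that meets every member of~$\Fam$, and
$\tau$ denotes the least size of a hitting set. Our families never contain the
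empty set, so $A$ is always a hitting set.

\begin{construction}[Two read-once formulas for a family]
\label{con:pair}
Let $\theta$ present $\Fam$ and have variable set~$V$. We may assume that
$\theta$ is in negation normal form and has no constants. Regard the elements of
$A$ as further variables, and form
\[
\theta^+=\theta\wedge\bigwedge_{a\in A}(a\vee\neg\sigma_a)\wedge
\bigwedge_{v\in V}(v\vee\neg v).
\]
Replace each occurrence of a literal over $V$ by its own new variable, and call
the result~$P$. Let $T$ be the set of new variables, and let $T_\lambda\ne
\emptyset$ be the set of those that replace the literal~$\lambda$. Put
\[
Q=\bigvee_{v\in V}\Bigl(\bigvee_{t\in T_v}t\;\wedge\bigvee_{t\in T_{\neg v}}t\Bigr).
\]
Then $P$ is read-once with variable set $T\cup A$, and $Q$ is read-once with
variable set~$T$.
\end{construction}

\begin{claim}
\label{cl:pair}
A set $I\subseteq A$ is a hitting set if and only if every assignment with $P=1$
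and $Q=0$ makes some variable in $I$ true.
\end{claim}

\begin{proof}
Suppose that $S\in\Fam$ is disjoint from~$I$. Take a satisfying assignment of
$\theta$ that yields~$S$, set $a=\sigma_a$ for all $a\in A$, and give each $t\in T$
the value of the literal it replaces. Then $P=1$, $Q=0$, and all variables in $I$
are false.

Conversely, take an assignment with these three properties. Make $v\in V$ true
if and only if some variable in $T_v$ is true. As $Q=0$, every true variable in
$T$ now stands for a true literal. Since $P$ is monotone, $\theta^+$ is
satisfied. Hence $\{a\mid\sigma_a=1\}$ is a member of~$\Fam$, and the clauses
$a\vee\neg\sigma_a$ show that it is disjoint from~$I$.
\end{proof}

We now add three switches. They give us control over every variable, whatever
the family may be.

\begin{construction}[The selector]
\label{con:selector}
With new variables $e,g,h$, and for $I\subseteq A$, let
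\[
P^*=(P\vee e)\wedge(g\vee h),\qquad
Q^*=(g\wedge Q)\vee\Bigl(e\wedge\bigvee_{a\in A}a\Bigr),\qquad
B_I=h\vee\bigvee_{a\in I}a .
\]
The variables in $T\cup A\cup\{e,g,h\}$ are the \emph{control variables}. Each of
them occurs once in~$P^*$, and each except $h$ occurs once in~$Q^*$. An
assignment $\pi$ to them is \emph{valid} if $P^*=1$ and $Q^*=0$. We write
$b(\pi)$ for the value of~$B_A$. The \emph{rest assignment} $\pi_0$ makes $e$ and
$g$ true and all other control variables false.
\end{construction}

\begin{claim}
\label{cl:selector}
The selector has the following properties.
\begin{enumerate}
\item[(a)] If $I$ is a hitting set, then $B_I(\pi)=b(\pi)$ for all valid $\pi$.
\item[(b)] The rest assignment is valid, and $b(\pi_0)=0$. Changing $h$ to true
  gives a valid assignment with $b=1$.
\item[(c)] If $I\subseteq A$ is not a hitting set, then some valid assignment
  with $b=1$ agrees with $\pi_0$ on $I\cup\{g,h\}$.
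\item[(d)] For every control variable $v$, some assignment to the other control
  variables reduces $(P^*,Q^*)$ to $(v,0)$. If $v\ne h$, another one reduces
  $(P^*,Q^*)$ to $(1,v)$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Let $\pi$ be valid. If $h=1$, then $B_I=B_A=1$. If $h=0$, then $g=1$ and hence
$Q=0$. In that case, $e=1$ forces all variables in $A$ to be false, so
$B_I=B_A=0$, while $e=0$ forces $P=1$, so $B_I=B_A=1$ by Claim~\ref{cl:pair}.

(b) This is immediate.

(c) Claim~\ref{cl:pair} gives an assignment with $P=1$ and $Q=0$ that is false
on~$I$. Extend it by $e=0$, $g=1$, and $h=0$. The extension is valid, and $b=1$
because $A$ is a hitting set.

(d) Setting $e=g=0$ and $h=1$ gives $(P,0)$. Setting $e=g=h=1$ gives
$(1,Q\vee\bigvee_{a\in A}a)$. Both $P$ and $Q\vee\bigvee_{a\in A}a$ are read-once
with variable set $T\cup A$, which settles the case $v\in T\cup A$. The remaining
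cases are covered by the following assignments, where $T\cup A=c$ means that all
these variables have value~$c$:
\[
\begin{array}{c|l|l}
v&\text{for }(v,0)&\text{for }(1,v)\\\hline
e&T\cup A=0,\ g=1,\ h=0&T\cup A=1,\ g=0,\ h=1\\
g&T\cup A=0,\ e=1,\ h=0&T\cup A=1,\ e=0,\ h=1\\
h&T\cup A=0,\ e=1,\ g=0&
\end{array}
\]
This proves the claim.
\end{proof}

\subsection{Formulas Whose Optimal Size Is Known Exactly}

\begin{construction}[For the hardness of $\Test$ and $\Odd$]
\label{con:exact}
Take a selector and three new variables $u,y,z$. For a hitting set~$I$, let
\[
\varphi_I=Q^*\vee\Bigl(P^*\wedge u\wedge\bigl(z\vee(y\wedge B_I)\bigr)\Bigr).
\]
By Claim~\ref{cl:selector}(a), all these monotone formulas compute the same
function~$F$. Give weight $1$ to the variables in $A\cup\{h\}$ and weight $|A|+1$
to the other control variables. Let $\kappa=|P^*|_w+|Q^*|_w$, and give each of
$u,y,z$ the weight $H=\kappa+|A|+2$. Then
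\[
|\varphi_I|_w=\kappa+3H+|I|+1<4H .
\]
\end{construction}

For the next three claims, let $\psi$ be any formula for $F$ in negation normal
form with $|\psi|_w<4H$. A \emph{context} $C$ is a formula with one leaf marked as
a hole, and $C[\chi]$ results from putting $\chi$ into the hole. The contexts
below have only $\wedge$ and $\vee$ gates above the hole. Under any assignment,
such a context acts on the hole as a constant or as the identity.

\begin{claim}
\label{cl:shape}
Up to the order of arguments,
\[
\psi=C\bigl[\psi_u\wedge C'[\psi_y\vee\psi_z]\bigr],
\]
where $\psi_u$, $\psi_y$, and $\psi_z$ contain the only occurrences of $u$, $y$,
and~$z$, respectively. Under every valid assignment~$\pi$, both contexts act as
the identity, and $\psi_u=u$, $\psi_z=z$, and $\psi_y=y\wedge b(\pi)$.
\end{claim}

\begin{proof}
Under a valid assignment with $b=1$, we have $F=u\wedge(y\vee z)$. So each of the
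three variables occurs in~$\psi$, and by the weight bound it occurs exactly once.
That occurrence is not negated, as $F$ is monotone and depends on the variable.
The paths from the three leaves to the root merge at two gates. Under the
assignment just considered, none of the three variables disappears, so $\psi$
collapses to these two gates applied to $u$, $y$, and~$z$. Up to order, the only
formula of this kind that computes $u\wedge(y\vee z)$ is $u\wedge(y\vee z)$. This
gives the stated form.

Under an arbitrary valid~$\pi$, we have $F=u\wedge(z\vee(y\wedge b(\pi)))$, which
depends on $u$ and~$z$. Hence none of $C$, $C'$, $\psi_u$, $\psi_z$ is constant.
Setting $u=1$ and $z=0$ then shows that $\psi_y=y\wedge b(\pi)$.
\end{proof}

We count the control variables inside and outside $\psi_y$ separately.

\begin{claim}
\label{cl:inside}
The occurrences of control variables in $\psi_y$ have total weight at least
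$\tau+1$.
\end{claim}

\begin{proof}
If $\psi_y$ contains a variable from $T\cup\{e,g\}$, that variable alone has
weight $|A|+1\ge\tau+1$. Suppose that it contains none. By Claim~\ref{cl:shape},
the control variables in $\psi_y$ determine $b$ on valid assignments. By
Claim~\ref{cl:selector}(b) they include~$h$. By Claim~\ref{cl:selector}(c), those
in $A$ form a hitting set.
\end{proof}

\begin{claim}
\label{cl:outside}
Outside $\psi_y$, the variable $h$ occurs at least once and every other control
variable occurs at least twice. These occurrences have total weight at
least~$\kappa$.
\end{claim}

\begin{proof}
Let $v$ be a control variable, and let $\pi_\wedge$ and $\pi_\vee$ be the partial
assignments from Claim~\ref{cl:selector}(d), the second one existing for
$v\ne h$. Together with $z=1$, they reduce $F$ to $u\wedge v$ and to $u\vee v$,
respectively. Moreover, $\pi_\wedge$ becomes valid if we set $v=1$, and $\pi_\vee$
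becomes valid if we set $v=0$. Consequently, each of $C$, $C'$, $\psi_u$, $\psi_z$
that does not contain $v$ behaves as in Claim~\ref{cl:shape} under $\pi_\wedge$
and~$\pi_\vee$, for \emph{both} values of~$v$.

If $v$ does not occur outside~$\psi_y$, then $\pi_\wedge$ and $z=1$ reduce $\psi$
to $u$ instead of $u\wedge v$. So $v$ occurs outside~$\psi_y$. Now let $v\ne h$,
and suppose that there is only one such occurrence.

If it lies in neither $C$ nor~$\psi_u$, then $\pi_\vee$ and $u=0$ force $\psi=0$.
This contradicts the fact that $F=u\vee v$ under $\pi_\vee$ and $z=1$.

So it lies in $C$ or~$\psi_u$, and not in $C'$ or~$\psi_z$. With $z=1$, both
partial assignments then make $C'[\psi_y\vee\psi_z]$ identically true. Thus the
formula $C[\psi_u]$, in which $u$ and $v$ occur once each, reduces to $u\wedge v$
under $\pi_\wedge$ and to $u\vee v$ under~$\pi_\vee$. Consider the gate at which
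the paths from $u$ and $v$ to the root merge. If it is an $\wedge$ gate, every
assignment to the other variables leaves a constant, a literal, or a conjunction
of two literals, so $u\vee v$ cannot arise. If it is an $\vee$ gate, then
$u\wedge v$ cannot arise. This is a contradiction.

The occurrences we have found are as many as in $P^*$ and $Q^*$ together, which
gives the bound on the weight.
\end{proof}

\begin{claim}
\label{cl:exact}
Over both $\{\wedge,\vee,\neg\}$ and $\{\wedge,\vee\}$, the optimal size of $F^w$
is $\kappa+3H+\tau+1$. In particular, $\varphi_I^w$ is minimal if and only if
$|I|=\tau$.
\end{claim}

\begin{proof}
A smallest hitting set gives a monotone formula for $F$ of this weight, which is
less than~$4H$. Claims~\ref{cl:shape}--\ref{cl:outside} therefore apply to a
formula of least weight, and they give the matching lower bound. Now use
Lemma~\ref{lem:weights}.
\end{proof}

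It remains to choose the family. We merge several sentences in such a way that
each false one adds exactly one element to a smallest hitting set.

\begin{construction}[A family that counts false sentences]
\label{con:count}
Let $\Phi_1,\dots,\Phi_m$ be sentences on disjoint variables, where $\Phi_i$ has
$n_i$ existential variables. Let $A_i$ consist of the $2n_i$ literals over these
variables and one more element~$c_i$, and put $A=\bigcup_iA_i$. For each~$i$, the
family $\Fam$ contains
\begin{itemize}
\item the set $\{x,\neg x\}$ for each existential variable $x$ of $\Phi_i$, and
\item for each bad assignment $\xi$ of $\Phi_i$, the set consisting of $c_i$ and
  the literals in $A_i$ that are false under~$\xi$.
\end{itemize}
Membership in $\Fam$ is an $\np$ condition. Let $I_0$ consist of all positive
literals and all~$c_i$. This is a hitting set of size $m+\sum_in_i$.
\end{construction}

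\begin{claim}
\label{cl:count}
If exactly $j$ of the sentences are true, then $\tau=|I_0|-j$.
\end{claim}

\begin{proof}
The sets $A_i$ can be treated separately. A hitting set needs at least $n_i$
elements of~$A_i$, and $n_i+1$ suffice. If it has exactly~$n_i$, these are the
literals that are true under some assignment~$\alpha$. They meet the set
belonging to a bad $\xi$ if and only if $\alpha\ne\xi$. So $n_i$ elements suffice
if and only if $\Phi_i$ has a good assignment.
\end{proof}

The next lemma is Wagner's criterion~\cite{Wag87} at the next level of the
hierarchy (see also~\cite{LM17}). We include the short proof.

\begin{lemma}
\label{lem:wagner}
It is $\Theta_3^p$-hard to decide whether a list of sentences contains an odd
number of true ones.
\end{lemma}

\begin{proof}
Consider a polynomial-time machine that asks $r$ parallel queries to a set
$O\in\Sigma_2^p$. For $1\le i\le r$, let $X_i$ state that at least $i$ queries are
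in~$O$. For $0\le i\le r$, let $Y_i$ state that at least $i+1$ queries are in~$O$,
or that there are $i$ queries in $O$ such that the machine accepts when just
these are answered positively. All of these are $\Sigma_2^p$ statements and can
be turned into sentences. Suppose that exactly $j$ queries are in~$O$. The true
statements are $X_1,\dots,X_j$ and $Y_0,\dots,Y_{j-1}$, together with $Y_j$ if and
only if the machine accepts.
\end{proof}

\subsection{Formulas with a Gap}

For the approximation results we need a family with a large gap in~$\tau$, and a
function whose formulas pay for a hitting set many times over.

\begin{construction}[A family with a gap]
\label{con:code}
Let $\Phi$ be a sentence with $n$ existential variables, and let $\Gamma$ be a
positive integer. Put $\ell=2\Gamma n$, choose a prime $p$ with
$\ell n\le p\le2\ell n$, and let
\[
k=np,\qquad D=\Gamma k=\ell p/2,\qquad
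A=\{1,\dots,n\}\times\mathbb{F}_p\times\mathbb{F}_p .
\]
For a string $\beta\in\{0,1\}^i$ with $1\le i\le n$, let
\[
E(\beta)=\Bigl\{\Bigl(i,\,\zeta,\,\sum_{j=1}^i\beta_j\zeta^{j-1}\Bigr)
\Bigm|\zeta\in\mathbb{F}_p\Bigr\}.
\]
A set $X\subseteq A$ \emph{supports} $\beta$ if $E(\beta')\subseteq X$ for every
nonempty prefix $\beta'$ of~$\beta$. The family $\Fam$ consists of the sets
$A\setminus X$ such that $|X|<D$ and every string in $\{0,1\}^n$ supported by $X$
is bad. As $|A|\ge D$, none of these sets is empty.
\end{construction}

\begin{claim}
\label{cl:code}
A formula presenting $\Fam$ can be constructed in time polynomial in $\Gamma$ and
the length of~$\Phi$. If $\Phi$ is true, then $\tau\le k$. If $\Phi$ is false,
then $\tau\ge D$.
\end{claim}

\begin{proof}
For distinct strings of equal length, the sets $E(\beta)$ have $p$ elements each
and share fewer than~$n$. The union of $\ell$ such sets therefore has at least
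$\ell p-\ell^2n/2\ge D$ elements. So a set $X$ with $|X|<D$ supports fewer than
$\ell$ strings of each length. Supported strings are closed under taking nonempty
prefixes, so they can be listed in polynomial time, in order of length. One can
then guess a witness that each listed string of length $n$ is bad. Hence
membership in $\Fam$ is an $\np$ condition.

If $\alpha$ is good, let $I$ be the union of $E(\beta)$ over its $n$ nonempty
prefixes. Then $|I|=k$. Every $X\supseteq I$ supports~$\alpha$, so $I$ is a hitting
set. If all assignments are bad, then every $X$ with $|X|<D$ misses the member
$A\setminus X$ of~$\Fam$.
\end{proof}

\begin{construction}[For the hardness of $\Gap$]
\label{con:gap}
Take the selector for the family from Construction~\ref{con:code}. Replace each
$t\in T$ by a disjunction of $D$ new variables, and replace $e$ by a conjunction
of $D$ new variables. We call the result a \emph{block}, and keep the names $P^*$,
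$Q^*$, and~$B_I$. In the rest assignment of a block, each copy of a variable has
the value that $\pi_0$ gives to that variable. Let $q=|P^*|+|Q^*|$ after the
replacement, and note that $q\ge D\ge\Gamma$.

Take $2q$ copies of the block on disjoint variables, and new variables $y_{ij}$
for $1\le i,j\le q$. For a hitting set~$I$, let
\[
\chi_I=\bigvee_{l=1}^{2q}Q^*_l\;\vee\;\Bigl(\bigwedge_{l=1}^{2q}P^*_l\;\wedge
\bigvee_{1\le i,j\le q}\bigl(B_{I,i}\wedge B_{I,q+j}\wedge y_{ij}\bigr)\Bigr),
\]
where the last subscript of $P^*$, $Q^*$, and $B$ names the block. If some block
has an invalid assignment, the value of $\chi_I$ does not depend on~$I$. By
Claim~\ref{cl:selector}(a), it does not depend on $I$ otherwise either. So all
these monotone formulas compute the same function~$G$.

Give each $y_{ij}$ a weight $W$, to be chosen later, and give the block variables
weight~$1$. Then $|\chi_I|_w=q^2(2|I|+4+W)$. Hence,
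\begin{equation}
\label{eq:yes}
\text{if $\Phi$ is true, then $G$ has a monotone formula of weight at most }
q^2(6k+W).
\end{equation}
\end{construction}

If $\Phi$ is false, any $y_{ij}$ can be selected without disturbing a prescribed
small set of variables.

\begin{claim}
\label{cl:hide}
Let $\Phi$ be false, let $1\le i,j\le q$, and let $Z$ be a set of fewer than $D$
block variables. Some assignment to all block variables agrees with the rest
assignments on $Z$ and reduces $G$ to~$y_{ij}$.
\end{claim}

\begin{proof}
Consider block~$i$. The variables of $Z$ in its copy of $A$ do not form a hitting
set, by Claim~\ref{cl:code}. Claim~\ref{cl:selector}(c) gives a valid assignment
of the original selector with $b=1$ that agrees with $\pi_0$ on these variables
and on $g$ and~$h$. Whenever this assignment differs from $\pi_0$ on a variable in
$T\cup\{e\}$, we realize the difference by flipping one of the $D$ copies of that
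variable, chosen outside~$Z$. Do the same in block $q+j$, and leave all other
blocks at rest. Now all blocks are valid, and $b=1$ holds in just these two.
\end{proof}

A \emph{piece} of a formula is a subformula in which at most one proper
subformula has been replaced by a hole. The \emph{state} of a piece under an
assignment is the pair of values that it takes when the hole is set to $0$ and
to~$1$. (The two values coincide if there is no hole.) The state depends only on
the variables that occur in the piece.

\begin{lemma}
\label{lem:pieces}
Let $\psi$ be a formula whose gates have at most $d\ge2$ arguments. Suppose that
$|\psi|_w\le U$ and that each variable has weight at most~$s$, where $s\le U$. Then
$\psi$ has a collection of at most $(2d+3)U/s$ pieces, each of weight at most
$ds$, such that every leaf lies in exactly one of them and the value of $\psi$ is
a function of their states.
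\end{lemma}

\begin{proof}
Call a node \emph{large} if its subformula has weight greater than~$s$. No leaf
is large. If the root is not large, take $\psi$ as the only piece. Otherwise the
large nodes form a tree. Call a large node a \emph{joint} unless it has exactly
one large child. Joints without large children have disjoint subformulas, so
there are at most $U/s$ of them. There are fewer joints with two or more large
children, so there are at most $2U/s$ joints in all. Take the subformula at each
non-large child of a joint as a piece. This gives at most $2dU/s$ pieces.

The other large nodes form at most $2U/s$ paths, each ending directly above a
joint. The non-large children of a node on such a path have total weight at most
$(d-1)s$. Cut each path into stretches from the top, ending a stretch as soon as
the weight hanging off it exceeds $s$ or the path ends. There are at most
$U/s+2U/s$ stretches. Each stretch, with the subformulas hanging off it, is a
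piece of weight at most~$ds$, whose hole replaces the large child of its last
node.

Only the joints lie outside the pieces. Thus $\psi$ can be evaluated from the
bottom up once the states are known.
\end{proof}

We use one classical lower bound.

\begin{lemma}[Khrapchenko~\cite{Khr71}]
\label{lem:khr}
Let $f\colon\{0,1\}^n\to\{0,1\}$ be nonconstant, and let $M$ be the number of
pairs in $f^{-1}(0)\times f^{-1}(1)$ at Hamming distance one. Every formula for
$f$ over $\{\wedge,\vee,\neg\}$ has size at least
$M^2/(|f^{-1}(0)|\cdot|f^{-1}(1)|)$.
\end{lemma}

The denominator is at most $4^{n-1}$. So for a formula of size at most $L$ and a
uniformly random assignment, the expected number of variables whose flip changes
the value is $2M/2^n\le\sqrt L$. This bound also holds for constant functions.

\begin{claim}
\label{cl:demorgan}
Let $\Delta$ be a positive integer, and choose $\Gamma=8000\Delta^3$ and $W=k$. If
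$\Phi$ is false, then every formula for $G$ over $\{\wedge,\vee,\neg\}$ has weight
greater than $\Delta q^2W$.
\end{claim}

\begin{proof}
Suppose that $\psi$ computes $G$ and has weight at most $U=\Delta q^2W$. Apply
Lemma~\ref{lem:pieces} with $d=2$ and $s=1800\Delta^2W$. Here $s\le U$ because
$q\ge\Gamma$. We obtain at most $7q^2/(1800\Delta)$ pieces. Each has at most
$3600\Delta^2$ occurrences of $y$-variables and at most $3600\Delta^2k$
occurrences of block variables.

Put all blocks at rest. The two components of the state of a piece are now
computed by formulas of size at most $3600\Delta^2$ in the $y$-variables. Choose
the values of the $y$-variables uniformly at random, and call $y_{ij}$
\emph{visible} if flipping it changes the state of some piece. By
Lemma~\ref{lem:khr}, the expected number of visible variables is at most
\[
\frac{7q^2}{1800\Delta}\cdot2\cdot60\Delta=\frac{7}{15}\,q^2<\frac{q^2}{2}.
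\]
Fix an assignment $\eta$ to the $y$-variables with fewer than $q^2/2$ visible
ones. There are at most $\Delta q^2$ occurrences of $y$-variables in~$\psi$, so at
most $q^2/2$ of these variables occur more than $2\Delta$ times. Hence some
$y_{ij}$ is not visible and occurs at most $2\Delta$ times.

Let $Z$ be the set of block variables in the pieces that contain~$y_{ij}$. Then
$|Z|\le7200\Delta^3k<D$. Assign the block variables as in Claim~\ref{cl:hide},
assign the $y$-variables by~$\eta$, and flip~$y_{ij}$. The pieces that contain
$y_{ij}$ see only rest values of block variables, so their states do not change.
The states of the other pieces do not depend on~$y_{ij}$. Therefore the value of
$\psi$ does not change. But $G=y_{ij}$ under this assignment to the blocks, a
contradiction.
\end{proof}

Lemma~\ref{lem:khr} fails when parity gates are allowed. A counting argument
still shows that almost all $y$-variables must be read twice.

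\begin{claim}
\label{cl:anybasis}
Let $\B$ be a basis whose functions have at most $d\ge2$ arguments, and let $r$ be
a positive integer. Put $\rho=5r(2d+3)$, and choose $\Gamma=6rd\rho+1$ and
$W=6rk$. If $\Phi$ is false, then every $\B$-formula for $G$ has weight greater
than $(2-1/r)q^2W$.
\end{claim}

\begin{proof}
Suppose that $\psi$ computes $G$ and has weight at most $(2-1/r)q^2W$. By
Claim~\ref{cl:hide}, $G$ depends on every~$y_{ij}$. So all $q^2$ of these variables
occur in~$\psi$, and at least $q^2/r$ of them occur exactly once. Apply
Lemma~\ref{lem:pieces} with $U=2q^2W$ and $s=\rho W$, noting that $q\ge\Gamma>\rho$.
There are at most $2q^2/(5r)$ pieces. Hence some piece contains three
$y$-variables that occur only once in~$\psi$. Set all other $y$-variables to~$0$.

Let $Z$ be the set of block variables in this piece. Then
$|Z|\le d\rho W<D$. With the variables in $Z$ at rest, the state of the piece is a
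function $\omega$ of our three variables. For each of the three,
Claim~\ref{cl:hide} gives an assignment to the blocks that leaves $Z$ at rest and
reduces $G$ to that variable. The states of the other pieces do not depend on the
three variables. So the value of each of them can be recovered from~$\omega$. Thus
$\omega$ maps eight assignments injectively to four states, which is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proofs}

We first treat the problems that ask for the exact optimum, and then
approximation and search.

\subsection{Recognizing Minimal Formulas}

\begin{theorem}
\label{thm:upper}
For every basis, $\Size$ is in $\Sigma_2^p$, $\Test$ is in $\Pi_2^p$, and $\Odd$ is
in $\Theta_3^p$.
\end{theorem}

\begin{proof}
A formula of size $k$ has an equivalent of size $k$ with $O(k+1)$ nodes. To see
this, replace variable-free subformulas by constants. At most $k$ gates then have
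two or more arguments that contain variables. The other gates form at most $2k$
chains, in which each gate acts as a unary function. There are four unary
functions. So in a chain of four or more gates, two initial segments (possibly
including the empty one) compute the same function, and the gates between them
can be deleted.

To decide $\Size$, accept if $k\ge|\varphi|$. Otherwise guess a formula of size at
most $k$ with $O(k+1)$ nodes in the variables of~$\varphi$, and check equivalence
with a universal quantifier. The bound for $\Test$ follows by taking
$k=|\varphi|-1$. For $\Odd$, ask about all $k\le|\varphi|$ in parallel.
\end{proof}

\begin{theorem}
\label{thm:test}
Over each of $\{\wedge,\vee,\neg\}$ and $\{\wedge,\vee\}$, the problem $\Test$ is
$\Pi_2^p$-complete. This remains true if minimality refers to the number of all
nodes, and if implication is added to the basis.
\end{theorem}

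\begin{proof}
Given a sentence~$\Phi$, apply Construction~\ref{con:count} with $m=1$, followed by
Constructions~\ref{con:pair}, \ref{con:selector}, and~\ref{con:exact}. Output
$\varphi_{I_0}^w$. All weights are polynomially bounded, so this takes polynomial
time. By Claims~\ref{cl:exact} and~\ref{cl:count}, the output is minimal if and
only if $\Phi$ is false.

Each formula $\varphi_I^w$ is monotone and free of constants, so it has exactly
$2|\varphi_I^w|-1$ nodes. Any formula of size $k$ with unary and binary gates has
at least $2k-1$ nodes. Hence the same reduction works when all nodes are counted.
Implications can be rewritten with $\neg$ and $\vee$ without changing the size, so
they do not affect the lower bound. In all these variants, membership in
$\Pi_2^p$ follows as in Theorem~\ref{thm:upper}.
\end{proof}

\begin{theorem}
\label{thm:odd}
Over each of $\{\wedge,\vee,\neg\}$ and $\{\wedge,\vee\}$, the problem $\Odd$ is
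$\Theta_3^p$-complete.
\end{theorem}

\begin{proof}
Apply the same constructions to a list of sentences, of which $j$ are true, and
let $\varphi=\varphi_{I_0}^w$. By Claims~\ref{cl:exact} and~\ref{cl:count}, the
optimal size of $\varphi$ is $|\varphi|-j$. If $|\varphi|$ is even, output~$\varphi$.
Otherwise output $\varphi\wedge x$ for a new variable~$x$. This raises the optimal
size by exactly one, since $x$ must occur and setting it to $1$ leaves a formula
for~$\varphi$. In both cases the optimal size is odd if and only if $j$ is odd.
Lemma~\ref{lem:wagner} and Theorem~\ref{thm:upper} complete the proof.
\end{proof}

\subsection{Approximating and Finding Minimal Formulas}

\begin{theorem}
\label{thm:gap}
There is an $\varepsilon>0$ such that, given a monotone formula $\varphi$ of size
$N$ and an integer~$K$, it is $\Sigma_2^p$-hard to distinguish the following
cases.
\begin{enumerate}
\item Some monotone formula equivalent to $\varphi$ has size at most $K$.
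\item Every formula over $\{\wedge,\vee,\neg\}$ equivalent to $\varphi$ has size
  greater than $N^\varepsilon K$.
\end{enumerate}
In particular, $\Gap_{N^\varepsilon}$ is $\Sigma_2^p$-hard over both bases.
\end{theorem}

\begin{proof}
Let $\Phi$ be a sentence of length $\nu\ge2$. Apply Construction~\ref{con:gap} with
the parameters of Claim~\ref{cl:demorgan} for $\Delta=7\nu$. Output
$\varphi=\chi_A^w$ and $K=7kq^2$. This takes polynomial time, so $N\le\nu^c$ for
some constant~$c$. If $\Phi$ is true, the first case holds by~\eqref{eq:yes}. If
$\Phi$ is false, Claim~\ref{cl:demorgan} and Lemma~\ref{lem:weights} show that every
equivalent formula has size greater than $\Delta q^2k=\nu K\ge N^{1/c}K$. Take
$\varepsilon=1/c$.
\end{proof}

\begin{theorem}
\label{thm:bases}
For every hard basis and every constant $\gamma$ with $1\le\gamma<2$, the problem
$\Gap_\gamma$ is $\Sigma_2^p$-hard. In particular, $\Size$ is $\Sigma_2^p$-complete
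for every hard basis.
\end{theorem}

\begin{proof}
Choose an integer $r$ with $2-1/r\ge\gamma(1+1/r)$. Given~$\Phi$, apply
Construction~\ref{con:gap} with the parameters of Claim~\ref{cl:anybasis}.
Translate $\chi_A^w$ into the basis by Lemma~\ref{lem:basis}, and output it with
the bound
\[
K=q^2(6k+W)=(1+1/r)q^2W .
\]
If $\Phi$ is true, the optimal size is at most~$K$, by~\eqref{eq:yes} and
Lemma~\ref{lem:basis}. If $\Phi$ is false, it exceeds $(2-1/r)q^2W\ge\gamma K$, by
Claim~\ref{cl:anybasis} and Lemma~\ref{lem:weights}. The statement about $\Size$
follows from the case $\gamma=1$ and Theorem~\ref{thm:upper}.
\end{proof}

\begin{theorem}
\label{thm:find}
Assume that $\Sigma_2^p\ne\Delta_2^p$. For no hard basis can $\Find$ be solved in
$\mathrm{FP}^{\np}$. Over $\{\wedge,\vee,\neg\}$ and $\{\wedge,\vee\}$, no function
in $\mathrm{FP}^{\np}$ always returns an equivalent formula whose size is at most
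$N^\varepsilon$ times the optimum, where $\varepsilon$ is as in
Theorem~\ref{thm:gap}.
\end{theorem}

\begin{proof}
Run such an algorithm on the formula produced in Theorem~\ref{thm:bases} or
Theorem~\ref{thm:gap}, and compare the size of its output with $K$ or with
$N^\varepsilon K$, respectively. This decides the truth of the given sentence
in~$\Delta_2^p$.
\end{proof}

Theorems~\ref{thm:upper}--\ref{thm:find} establish all entries of
Table~\ref{tab:main}.

\begin{thebibliography}{BBF+13}

\bibitem[BBF+13]{BBF+13}
D.~Baumeister, F.~Brandt, F.~Fischer, J.~Hoffmann, and J.~Rothe.
The complexity of computing minimal unidirectional covering sets.
\emph{Theory of Computing Systems}, 53(3):467--502, 2013. Preprint 2009.

\bibitem[BU11]{BU11}
D.~Buchfuhrer and C.~Umans.
The complexity of Boolean formula minimization.
\emph{Journal of Computer and System Sciences}, 77(1):142--153, 2011.

\bibitem[GJ79]{GJ79}
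M.~Garey and D.~Johnson.
\emph{Computers and Intractability: A Guide to the Theory of NP-Completeness}.
W.~H. Freeman, 1979.

\bibitem[HS90]{HS90}
H.~Hunt III and R.~Stearns.
The complexity of very simple Boolean formulas with applications.
\emph{SIAM Journal on Computing}, 19(1):44--70, 1990.

\bibitem[HS11]{HS11}
E.~Hemaspaandra and H.~Schnoor.
Minimization for generalized Boolean formulas.
In \emph{Proc.\ 22nd IJCAI}, 2011. Full version arXiv:1104.2312.

\bibitem[HW97]{HW97}
E.~Hemaspaandra and G.~Wechsung.
The minimization problem for Boolean formulas.
In \emph{Proc.\ 38th FOCS}, 1997.

\bibitem[HW02]{HW02}
E.~Hemaspaandra and G.~Wechsung.
The minimization problem for Boolean formulas.
\emph{SIAM Journal on Computing}, 31(6):1948--1958, 2002.

\bibitem[IMZ12]{IMZ12}
R.~Impagliazzo, R.~Meka, and D.~Zuckerman.
Pseudorandomness from shrinkage.
In \emph{Proc.\ 53rd FOCS}, 2012.

\bibitem[Jaa26]{Jaa26}
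R.~Jaakkola.
Propositional formula minimization is $\Sigma_2^p$-complete under many-one
reductions. arXiv:2610.34516, 2026.

\bibitem[Khr71]{Khr71}
V.~Khrapchenko.
A method of determining lower bounds for the complexity of $\Pi$-schemes.
\emph{Mathematical Notes}, 10:474--479, 1971.

\bibitem[LM17]{LM17}
T.~Lukasiewicz and E.~Malizia.
A novel characterization of the complexity class $\Theta_k^P$ based on counting
and comparison.
\emph{Theoretical Computer Science}, 694:21--33, 2017.

\bibitem[MS72]{MS72}
A.~Meyer and L.~Stockmeyer.
The equivalence problem for regular expressions with squaring requires
exponential space.
In \emph{Proc.\ 13th Symposium on Switching and Automata Theory}, pages
125--129, 1972.

\bibitem[Ne\v{c}66]{Nec66}
\`E.~Ne\v{c}iporuk.
A Boolean function.
\emph{Soviet Mathematics Doklady}, 7:999--1000, 1966.

\bibitem[Sto76]{Sto76}
L.~Stockmeyer.
The polynomial-time hierarchy.
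\emph{Theoretical Computer Science}, 3(1):1--22, 1976.

\bibitem[Uma99]{Uma99}
C.~Umans.
Hardness of approximating $\Sigma_2^p$ minimization problems.
In \emph{Proc.\ 40th FOCS}, 1999.

\bibitem[Uma01]{Uma01}
C.~Umans.
The minimum equivalent DNF problem and shortest implicants.
\emph{Journal of Computer and System Sciences}, 63(4):597--611, 2001.

\bibitem[Wag87]{Wag87}
K.~Wagner.
More complicated questions about maxima and minima, and some closures of NP.
\emph{Theoretical Computer Science}, 51:53--80, 1987.

\bibitem[Wra76]{Wra76}
C.~Wrathall.
Complete sets and the polynomial-time hierarchy.
\emph{Theoretical Computer Science}, 3(1):23--33, 1976.

\end{thebibliography}

\end{document}
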